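\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\A}{\mathcal A}
\newcommand{\KK}{\mathfrak K}
\newcommand{\BB}{\mathfrak B}
\newcommand{\kk}{\operatorname{KK}}
\newcommand{\ho}{\operatorname{Hol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
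\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{The Baum--Connes conjecture for foliated filtrations with nonpositively curved leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Baum--Connes conjecture for the monodromy groupoid of a foliated filtration of a closed manifold, when the holonomy acts isometrically on the graded normal bundle and the leaves are nonpositively curved with uniformly finite asymptotic Assouad--Nagata dimension. This covers every Riemannian foliation whose leaves are nonpositively curved and either locally symmetric, of any rank, or of dimension at most three. The theorem allows smooth coefficients. For example, torsion-free cocompact lattices of any rank satisfy the conjecture with coefficients in every smooth isometric or conformal action, and in every smooth action on a surface.
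\end{abstract}

\section{Introduction}

A foliated filtration of a manifold $M$ is a flag of subbundles $F=H^0\subset H^1\subset\dots\subset H^r=TM$ satisfying
$$[\Gamma(H^i),\Gamma(H^j)]\subset\Gamma(H^{i+j}),\qquad i,j\geq 0.$$
The bundle $F$ is then a foliation, and its holonomy acts on the graded normal bundle $\bigoplus_{i\geq1}H^i/H^{i-1}$. In this setting Cren \cite{Cren} associates a K-homology class with each transversally Rockland operator whose symbol is invariant, and computes it from the symbol under an amenability assumption. The index problem has a second half, which is to find the K-theory classes with which such an operator can be paired. For the reduced $C^*$-algebra this is the Baum--Connes conjecture for foliations. It is known for amenable and a-T-menable groupoids \cite{Tu2}, and it fails for some non-Hausdorff holonomy groupoids \cite{HLS}. In the presence of property (T), the main result is due to Lafforgue \cite{Laf07} and concerns leaves of strictly negative curvature. It leaves out the foliations by symmetric spaces of higher rank, for which strong property (T) obstructs the known methods \cite{Laf10}.

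In this article we prove the conjecture for a class of foliations that includes leaves of any rank. We assume that $M$ is closed, that the holonomy preserves a metric on the graded normal bundle, and that the leaves are nonpositively curved with uniformly finite asymptotic Assouad--Nagata dimension. Theorem \ref{Main} states that the assembly map of the monodromy groupoid is then an isomorphism. It remains one with coefficients in any smooth action whose graded vertical tangent bundle has a structure group with Kasparov element equal to $1$. In particular, every K-theory class of the reduced algebra is the index of a leafwise elliptic operator. The conjecture with arbitrary coefficients in higher rank is not settled here.

The closest earlier work is that of Ma, Tiwari and Yu \cite{MTY}. They prove the conjecture without coefficients for groups acting geometrically on CAT(0) spaces of finite asymptotic Assouad--Nagata dimension, by means of a subexponential Haagerup inequality. Such inequalities do not carry over to groupoids as they stand: for instance, a principal \'etale groupoid with rapid decay has polynomial growth \cite{Weygandt}. We prove instead an inequality in which the $L^2$-norm is taken after a small thickening in the transverse direction. The transverse filtration keeps the leafwise geometry under control across the thickening. It also shows that thickening costs little on the powers of a smooth element.

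The first part of the article fixes the geometric setting. The second proves the two decay estimates, using the path labelling method of \cite{MTY} along the leaves and Connes' triangular argument \cite{Connes86} across them. The last part adapts a homotopy of Lafforgue \cite{Laf02} to deduce the theorem, and applies it to transversally Rockland operators and to discrete group actions.

\section{Geometric preliminaries}

\subsection{The setting and the holonomy action}

Throughout, $M$ is a closed manifold and $F$ is a smooth foliation with a smooth leafwise metric of nonpositive sectional curvature. We write $G\rightrightarrows M$ for the monodromy groupoid. Its source fibres $G_x$ are the universal covers of the leaves. They are Hadamard manifolds whose geometry is bounded uniformly in $x$. The leafwise exponential map is a diffeomorphism $F\to G$. Hence $G$ is Hausdorff, and the length $\ell(g)$ of the geodesic representing $g$ is a proper function on $G$. We have $G=\ho(F)$ exactly when the holonomy covers of the leaves are simply connected.

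\begin{mydef}
Let $L\subset\GL_{n_1}(\R)\times\dots\times\GL_{n_k}(\R)$ be a closed subgroup with finitely many components. A vector bundle with an action of a Lie groupoid is \emph{of type $L$} if it has an invariant filtration by subbundles whose graded bundle has an invariant reduction of structure group to $L$. It is \emph{graded isometric} if $L$ can be taken compact, that is, if the successive quotients carry invariant Euclidean metrics.
\end{mydef}

We make two standing assumptions.
\begin{itemize}
\item[(A)] The normal bundle $TM/F$ is graded isometric.
\item[(B)] There are $n_0,c_0,t_0$ such that, for all $x\in M$ and $t\geq t_0$, the space $G_x$ is covered by $n_0$ families of sets of diameter at most $c_0t$, with distinct sets of one family at distance at least $t$.
\end{itemize}

Assumption (A) holds for a foliated filtration whose graded normal bundle has an invariant metric. Conversely, an invariant flag of length $k$ becomes a foliated filtration when its steps are given the degrees $k,\dots,2k-1$. The case of a single step is that of Riemannian foliations.

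\begin{ex}\label{ExB}
Assumption (B) holds if the leaves are locally symmetric. Indeed, symmetric spaces of nonpositive curvature have finite Nagata dimension \cite{LS}, the constants are unchanged by scaling and controlled under products, and only finitely many irreducible factors occur up to scale.

For a Riemannian foliation of a connected manifold, transport along horizontal geodesics shows that the $G_x$ are uniformly bi-Lipschitz to one another. It is then enough to check (B) on one leaf. So (B) also holds for Riemannian foliations whose leaves have dimension at most three \cite{JL} or negative curvature \cite{LS}.
\end{ex}

\begin{ex}
Let $\Gamma\subset S\times S'$ be a torsion-free irreducible cocompact lattice in a product of two connected semisimple Lie groups with trivial centre. Let $X$ be the symmetric space of $S$. The copies of $X$ form a Riemannian foliation of $\Gamma\backslash(X\times S')$ with simply connected leaves. Its reduced $C^*$-algebra is Morita equivalent to $C_0(S')\rtimes_r\Gamma$. If $S$ is simple of higher rank, the groupoid is not a-T-menable and the leaves are not negatively curved.
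\end{ex}

\begin{ex}
The orbits of a locally free action of an abelian unipotent subgroup on a compact homogeneous space satisfy (A) and (B). This foliation is in general not Riemannian. Both assumptions are stable under products.
\end{ex}

\subsection{Restriction to a transversal}

Choose a complete transversal $T$ which is a finite union of open discs, relatively compact in disjoint larger transversal discs. We may assume that there are a compact set $T_0\subset T$ and $c>0$ such that every point of $M$ is within leafwise distance $c$ of $T_0$. The restriction $\G=G|_T$ is a Hausdorff \'etale groupoid equivalent to $G$.

The set $\G_x$ is uniformly discrete in $G_x$, and its induced distance is $d(v,v')=\ell(v'v^{-1})$. There is $h>0$ such that a ball of radius $t$ in $G_x$ has volume at most $Ce^{ht}$ and contains at most $Ce^{ht}$ points of $\G_x$. Here and below, $C$ denotes a constant whose value may change.

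By (A), $T$ carries a finite invariant smooth measure $\mu$. The measure on $\G$ given by $\int f\,d\nu=\int_T\sum_{g\in\G_x}f(g)\,d\mu(x)$ is therefore invariant under inversion.

Fix a Riemannian metric on $M$ extending the leafwise one, and restrict it to $T$. We give $\G$ the sum of the pullbacks of this metric by $s$ and $r$, and write $\dist$ for the resulting length distance. It measures transverse displacement and should not be confused with $d$.

\begin{lem}\label{Distortion}
There is $N$ such that every smooth path $g_t$ in $\G$ satisfies
$$\Big|\frac{d}{dt}r(g_t)\Big|+\Big|\frac{d}{dt}\ell(g_t)\Big|\leq C(1+\ell(g_t))^N\Big|\frac{d}{dt}s(g_t)\Big|.$$
Consequently, for a compact set $K\subset T$ and $R\geq1$, there is a radius $\delta_R=c_KR^{-N}$ with the following properties. Let $g\in\G$ have length at most $R$, source $x\in K$ and range in $K$.
\begin{enumerate}
\item The length $\ell$ varies by at most $1$ along any path of length at most $\delta_R$ starting at $g$.
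\item There is a unique smooth section $y\mapsto g(y)$ of $s$ over $B(x,\delta_R)$ with $g(x)=g$. It is $CR^N$-Lipschitz.
\end{enumerate}
We call $g(y)$ the \emph{continuation} of $g$ to $y$. Distinct arrows of $\G_x$ have distinct continuations.
\end{lem}

\begin{proof}
Split the filtration of $TM/F$. The linear holonomy along a path of length $\ell$ is a product of at most $\ell+1$ block triangular maps. Their diagonal blocks are isometric and their other blocks are bounded. The norm of the product is thus bounded by a polynomial in $\ell$.

Let $V$ be the variation field of the leafwise geodesics representing $g_t$. Its normal component is the image of that of $\frac{d}{dt}s(g_t)$ under linear holonomy. This bounds $\frac{d}{dt}r(g_t)$, because $T$ is transverse. The acceleration in $M$ of a unit speed leafwise geodesic is normal and bounded. The first variation formula therefore gives
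$$\Big|\frac{d}{dt}\ell(g_t)\Big|\leq |V(0)|+|V(\ell)|+C\int_0^\ell|V^\perp|,$$
which proves the inequality and (1).

For (2), lift the radii of $B(x,\delta_R)$ through the local diffeomorphism $s$. If $c_K$ is small, the inequality keeps the lifts among the arrows of length at most $R+1$ with ends in a compact neighbourhood of $K$. That set is compact, so the lifts exist. Uniqueness and the last assertion hold because $\G$ is Hausdorff and \'etale.
\end{proof}

\section{Decay estimates}

\subsection{A Haagerup inequality along the leaves}

For a function $f$ on $\G$, let $\lambda_x(f)$ be the operator on $\ell^2(\G_x)$ with matrix $f(v'v^{-1})$, and put $\|\lambda(f)\|=\sup_x\|\lambda_x(f)\|$. We call $f$ symmetric if $f(g^{-1})=f(g)$. For $f\geq0$ and $\delta>0$, the \emph{thickening} of $f$ is
$$f^\delta(g)=\sup\{f(g'):\dist(g,g')<\delta\}.$$

\begin{thm}\label{Haagerup}
Let $K\subset T$ be compact and let $\eps>0$. For all sufficiently large $R$, every continuous symmetric $f\geq0$, supported on arrows of length at most $R$ with both ends in $K$, satisfies
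$$\|\lambda(f)\|\leq e^{\eps R}\,\|f^\delta\|_{L^2(\G,\nu)},\qquad \delta=e^{-\sqrt R}.$$
\end{thm}

For a single leaf, this is the vanishing of the decay rate in \cite[Theorem 1.4]{MTY}. Steps 2, 3 and 5 below follow that paper, with barycentres in place of iterated midpoints. Steps 1 and 4 deal with the transverse direction.

\begin{proof}
Fix integers $J$ and $n$, to be chosen at the end. The terms $o(R)$ may depend on $K,J,n$, but not on $f$. We assume $f\neq0$.

\medskip\noindent\emph{Step 1: choice of a thickening.}
For $0\leq i\leq n$, put $\delta_i=\delta^{n+1-i}$ and $f_i=f^{\delta_i}$. These functions are symmetric and lower semicontinuous. For large $R$ they are supported on arrows of length at most $R+1$ with ends in a fixed compact neighbourhood $K'$ of $K$. The norms $\|\lambda(f_i)\|$ increase with $i$ and lie between $\sup f$ and $Ce^{hR}\sup f$. We can therefore choose $i<n$ such that, with
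$$u=f_i,\qquad u'=f_{i+1},\qquad a=\|\lambda(u)\|,\qquad a'=\|\lambda(u')\|,$$
we have
\begin{equation}\label{Pigeon}
a'\leq(Ce^{hR})^{1/n}a.
\end{equation}
Since $2\delta_i\leq\delta_{i+1}$, we also have
\begin{equation}\label{Thick}
u(g)\leq u'(g')\quad\text{whenever}\quad\dist(g,g')<\delta_i.
\end{equation}

\medskip\noindent\emph{Step 2: localization.}
Choose $x$ with $\|\lambda_x(u)\|\geq a/2$. Apply (B) with $t=5R$, and shrink the sets so that they partition $\G_x$. The operator $\lambda_x(u)$ has propagation at most $2R$. Its restrictions to distinct sets of one family thus have orthogonal ranges. So one of the restrictions has norm at least $a/(4n_0)$.

Let $W$ be the $2R$-neighbourhood in $\G_x$ of the corresponding set, with the points whose range is outside $K'$ removed. Let $A$ be the compression of $\lambda_x(u)$ to $W$. Then $W$ is finite and lies in a ball of radius $DR$, where $D=5c_0+2$. The matrix $A$ is symmetric with nonnegative entries, and
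\begin{equation}\label{Local}
\|A\|\geq a/(4n_0).
\end{equation}
The weight of a path $(v_0,\dots,v_k)$ is $\prod_l u(v_{l+1}v_l^{-1})$. Its $u'$-weight is defined in the same way.

\medskip\noindent\emph{Step 3: labels.}
For a sequence $w=(v_0,\dots,v_{k-1})$ in a fibre of $G$, put $\Phi_w(\zeta)=\frac1k\sum_l d(v_l,\zeta)^2$. This function has a unique minimum point $b(w)$, which lies in every closed ball containing $w$. Write $\Var(w)$ for the minimum. Nonpositive curvature gives
\begin{equation}\label{Variance}
\Phi_w(\zeta)\geq\Var(w)+d(\zeta,b(w))^2.
\end{equation}
For each $w$ in $W$, choose a \emph{label} $\zeta(w)\in\G_x$ with range in $T_0$ and with $d(\zeta(w),b(w))\leq c$.

Let $k=2^j$ with $j<J$. For a label $\zeta$, let $A^{(k)}_\zeta(v,v')$ be the total weight of the paths $(v_0,\dots,v_k)$ in $W$ from $v$ to $v'$ with $\zeta(v_0,\dots,v_{k-1})=\zeta$. Thus $A^k=\sum_\zeta A_\zeta^{(k)}$.

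\medskip\noindent\emph{Step 4: paths with a given label.}
We claim that
\begin{equation}\label{Gain}
\|A^{(k)}_\zeta\|\leq e^{o(R)}\,(a')^{k-1}\,\|u'\|_{L^2}.
\end{equation}
Since $A_\zeta^{(k)}\leq A^k$ entrywise, the squared Hilbert--Schmidt norm of $A_\zeta^{(k)}$ is at most the total weight of the closed paths $(v_0,\dots,v_{2k}=v_0)$ in $W$ whose initial part $w=(v_0,\dots,v_{k-1})$ has label $\zeta$. After right translation by $\zeta^{-1}$, we may assume that $\zeta$ is a unit $y\in T_0$. All the $v_l$ then have length at most $2DR+c$.

Let $y'\in B(y,\delta\delta_i)$, and continue all the $v_l$ to $y'$. This operation is injective on paths. By Lemma \ref{Distortion}, for large $R$, each arrow $v_lv_{l'}^{-1}$ moves by less than $\delta_i$ and its length changes by at most $1$. By \eqref{Thick}, the $u'$-weight of the continued path is at least the weight of the original one.

Let $w'$ be the continuation of $w$. In the next two displays the constants depend only on $D$ and $c$. We have
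$$\Phi_{w'}(y')\leq\Phi_w(y)+CR\leq\Var(w)+CR.$$
Now take a point of $\G_{y'}$ with range in $T_0$ within distance $c$ of $b(w')$, and continue it back to $y$. Evaluating $\Phi_w$ at the resulting point gives
$$\Var(w)\leq\Var(w')+CR.$$
Hence $\Phi_{w'}(y')\leq\Var(w')+C_1R$ for a fixed $C_1$.

Call a point $\zeta'\in\G_{y'}$ \emph{admissible} for a sequence $w'$ if $\Phi_{w'}(\zeta')\leq\Var(w')+C_1R$. By \eqref{Variance}, a sequence has at most $Ce^{h\sqrt{C_1R}}$ admissible points. Let $\Psi(y')$ be the total $u'$-weight of the closed paths of length $2k$ in $\G_{y'}$ for whose first $k$ vertices the unit $y'$ is admissible. We have shown that
$$\|A_\zeta^{(k)}\|^2\leq\Psi(y')\qquad\text{for all }y'\in B(y,\delta\delta_i).$$

Write $\Psi(y')$ as a sum over the starting point $v_0\in\G_{y'}$, and use the invariance of $\nu$ under inversion. This translates each path so that it starts at a unit, and counts it once for each admissible point. Therefore
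$$\int_T\Psi\,d\mu\leq e^{o(R)}\int_T(u')^{*2k}\,d\mu=e^{o(R)}\|(u')^{*k}\|_{L^2}^2\leq e^{o(R)}(a')^{2k-2}\|u'\|_{L^2}^2.$$
The ball $B(y,\delta\delta_i)$ has measure at least $e^{-o(R)}$, and \eqref{Gain} follows.

\medskip\noindent\emph{Step 5: counting the labels.}
Let $m$ be a multiple of $2^J$. Then $\Tr A^m\geq\|A\|^m$, and $\Tr A^m$ is the total weight of the closed paths $(v_l)_{l\in\Z/m}$ in $W$. Fix such a path. Let $b_l^j$ be the barycentre of $(v_l,\dots,v_{l+2^j-1})$, and let $V_j$ be the mean over $l$ of the variance of this sequence. Applying \eqref{Variance} to the two halves of a sequence of length $2^{j+1}$ gives
$$V_{j+1}\geq V_j+\frac1{4m}\sum_l d(b_l^j,b^j_{l+2^j})^2.$$
Also $V_J\leq D^2R^2$. So for some $j<J$ the mean of $d(b^j_l,b^j_{l+2^j})$ is at most $\theta R$, where $\theta=2D/\sqrt J$. The same bound holds for the mean over some residue class of $l$ modulo $k=2^j$. After a rotation of the path, which preserves its weight, this is the class of $0$. The path then splits into $m/k$ blocks whose successive labels satisfy
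$$\sum_l d(\zeta_l,\zeta_{l+1})\leq\frac mk(\theta R+2c).$$

Since $\sum_{\zeta'}e^{-(h+1)d(\zeta,\zeta')}\leq C$, there are at most $C_W\big(Ce^{(h+1)\theta R}\big)^{m/k}$ such label sequences, with $C_W$ independent of $m$. The paths with a given sequence have total weight
$$\Tr\big(A^{(k)}_{\zeta_1}\cdots A^{(k)}_{\zeta_{m/k}}\big)\leq|W|\max_\zeta\|A^{(k)}_\zeta\|^{m/k}.$$
Sum over $j$ and over the rotations, take $m$-th roots and let $m\to\infty$. For some $k=2^j$ with $j<J$ we obtain
$$\|A\|^k\leq Ce^{(h+1)\theta R}\max_\zeta\|A^{(k)}_\zeta\|.$$
Together with \eqref{Pigeon}, \eqref{Local} and \eqref{Gain}, this yields
$$a\leq\exp\Big((h+1)\theta R+\frac{2^Jh}{n}R+o(R)\Big)\|u'\|_{L^2}.$$
Choose $J$ with $(h+1)\theta<\eps/3$, and then $n$ with $2^Jh/n<\eps/3$. Since $\|\lambda(f)\|\leq a$ and $u'\leq f^\delta$, the theorem follows.
\end{proof}

\subsection{Transverse derivatives}\label{Transverse}

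A \emph{$G$-manifold} is a manifold $Z$ with a submersion $\pi\colon Z\to M$ and a smooth action of $G$. Until Section \ref{SectionMain}, we fix a $G$-manifold $Z$ whose vertical tangent bundle $\ker d\pi$ is graded isometric. Put
$$\ZZ=\pi^{-1}(T),\qquad\HH=\G\ltimes\ZZ.$$
The groupoid $\HH$ is Hausdorff and \'etale, and $C^*_r(\HH)$ is Morita equivalent to $C_0(Z)\rtimes_rG$.The bundle $T\ZZ$ is an extension of $\pi^*TT$ by the vertical bundle, so it is graded isometric for $\HH$. We pull $\ell$ back to $\HH$ and use the notation $\|\lambda(\cdot)\|$ as before. For a matrix-valued function $b$, we write $|b|$ for its pointwise norm.

\begin{prop}\label{Powers}
Let $b\in M_N(C_c^\infty(\HH))$ be self-adjoint, with reduced norm at most $1/2$. Then $\|\lambda(|b^n|)\|\leq2^{-n}e^{o(n)}$.
\end{prop}

\begin{proof}
The support of $b$ has its ends in a compact set $\Omega\subset\ZZ$ and its lengths bounded by some $R_0\geq1$. Then $b^n$ has its ends in $\Omega$ and its lengths bounded by $R=nR_0$. Fix $k>\frac12\dim\ZZ$. For a smooth function $a$ on $\HH$, let $j^ka(\eta)$ be its $k$-jet at $\eta$, read in the source coordinate. We first prove that
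\begin{equation}\label{Jets}
\sup_z\sum_{\eta\in\HH_z}|j^kb^n(\eta)|^2\leq Cn^C4^{-n}.
\end{equation}

The idea is Connes' \cite{Connes86}; see also \cite{JS} for crossed products. Let $E\to\ZZ$ be the bundle dual to the $k$-jets of functions. Its fibre $E_z$ consists of the distributions of order at most $k$ supported at $z$. Define $\mathcal J(a)(\eta)\colon E_{s(\eta)}\to E_{r(\eta)}$ as multiplication by the germ of $a$ at $\eta$, followed by push-forward under the local diffeomorphism determined by $\eta$. Then $\mathcal J(a*a')=\mathcal J(a)*\mathcal J(a')$. Pairing with the constant function $1$ shows that $|j^ka(\eta)|\leq C\|\mathcal J(a)(\eta)\|$ over $\Omega$.

The filtration of $E$ by order has quotients $\operatorname{Sym}^lT\ZZ$. It can thus be refined to an invariant filtration with invariant metrics on the quotients. On each quotient, multiplication by a germ acts through its value.

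Split this filtration, and let $\mathcal J(b)$ act by convolution on $\ell^2(\HH_z,r^*E)\otimes\CC^N$. The resulting operator is block triangular. The isometric action trivializes the graded bundle along $\HH_z$, so the diagonal blocks are unitarily equivalent to multiples of $\lambda_z(b)$ and have norm at most $1/2$. The other blocks are bounded uniformly in $z$, because $b$ has compact support. Hence $\|\mathcal J(b)^n\|\leq Cn^C2^{-n}$. Applying $\mathcal J(b)^n$ to a basis of the fibre over the unit $z$ gives \eqref{Jets}.

Next put $f(g)=\sup_z|b^n(g,z)|$. This function on $\G$ is continuous and symmetric, and $\|\lambda(|b^n|)\|\leq\|\lambda(f)\|$. Let $\delta=e^{-\sqrt R}$, let $x\in T$, and let $g\in\G_x$ satisfy $f^\delta(g)\neq0$. For large $n$, the arrow $g$ has length at most $R+1$ and ends in a fixed compact set. By Lemma \ref{Distortion},
$$\beta_g(z)=b^n\big(g(\pi(z)),z\big)$$
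is a smooth function on $\pi^{-1}B(x,\delta_{R+1})$. It vanishes outside $\Omega$.

Every arrow $g'$ with $\dist(g,g')<\delta$ is a continuation of $g$ to a point of $B(x,\delta)$, and $\delta$ is much smaller than $\delta_{R+1}$. The Sobolev inequality on balls of radius comparable to $\delta_{R+1}$ therefore gives
$$f^\delta(g)^2\leq Cn^C\int_{\Omega\cap\pi^{-1}B(x,\delta_{R+1})}|j^k\beta_g(z)|^2\,dz.$$
Distinct arrows $g\in\G_x$ have distinct continuations. Summing over $g$ and using \eqref{Jets}, we find
$$\sum_{g\in\G_x}f^\delta(g)^2\leq Cn^C4^{-n}.$$
Integrate over $x$ and apply Theorem \ref{Haagerup}.
\end{proof}

For $\eps>0$, let $\A_\eps$ be the completion of $C_c(\HH)$ for the algebra norm
$$\|a\|_\eps=\|\lambda(e^{\eps\ell}|a|)\|.$$
It maps contractively to $C^*_r(\HH)$. We write $\A_\eps^+$ for its unitization.

\begin{cor}\label{Representative}
Every class in $K_0(C^*_r(\HH))$ has the form $[p]-[p_0]$, where $p\in M_N(\A_\eps^+)$ is a self-adjoint idempotent for some $N$ and some $\eps>0$, and $p_0$ is its scalar part.
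\end{cor}

\begin{proof}
Represent the class by a projection with scalar part $p_0$. Approximate this projection by a self-adjoint element $e\in p_0+M_N(C_c^\infty(\HH))$, so that $b=4(e-e^2)$ has reduced norm at most $1/2$. The class is then represented by
$$p=\tfrac12+\big(e-\tfrac12\big)(1-b)^{-1/2}.$$
By Proposition \ref{Powers}, $\|b^n\|_\eps\leq e^{\eps nR_0+o(n)}2^{-n}$. So the binomial series for $(1-b)^{-1/2}$ converges in $M_N(\A_\eps^+)$ as soon as $e^{\eps R_0}<2$.
\end{proof}

\section{The assembly map}

\subsection{The Kasparov element}

The groupoid $\G$ acts properly and isometrically on the field of Hadamard manifolds $G^x=r^{-1}(x)$. Kasparov's Dirac and dual Dirac elements \cite[\S5]{Kasparov}, in their groupoid form \cite{LeGall,Tu1}, give an idempotent $\gamma_\G\in\kk^\G(C_0(T),C_0(T))$. We use the following standard consequence: for every coefficient algebra, the reduced assembly map is injective, and its image is the image of the action of $\gamma_\G$ on the K-theory of the reduced crossed product.

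For $z\in\ZZ$, let $X_z=G^{\pi(z)}$, with the unit $o_z$ as base point, and let $m=\dim X_z$. An arrow $\eta\in\HH$ gives an isometry $X_{s(\eta)}\to X_{r(\eta)}$, which sends $o_{s(\eta)}$ to a point at distance $\ell(\eta)$ from $o_{r(\eta)}$.

Let $\rho_z$ be the average of $d(o_z,\cdot)$ against a normalized smooth nonnegative function of the distance, supported in a small interval. We have the following properties.
\begin{itemize}
\item $|\rho_z-d(o_z,\cdot)|\leq1$, and each derivative of $\rho_z$ of positive order is uniformly bounded.
\item Outside a ball of fixed radius, $d\rho_z$ is within $1/2$ of the unit radial form.
\item The function $\psi_\eta=\eta\rho_{s(\eta)}-\rho_{r(\eta)}$ is bounded by $\ell(\eta)$. The form $d\psi_\eta$ tends to zero at infinity with all its derivatives, locally uniformly in $\eta$.
\end{itemize}
The first two come from bounded geometry and Hessian comparison. The last one holds because, in nonpositive curvature, the angle subtended by two fixed points tends to zero at infinity.

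Put $d_t=e^{-t\rho}de^{t\rho}=d+t\,d\rho\wedge$ and $D_t=d_t+d_t^*$. Then $D_t^2=\Delta+t^2|d\rho|^2+tB$, with $B$ a uniformly bounded endomorphism. Fix $t_1>h$ so large that the potential $t_1^2|d\rho|^2+t_1B$ is at least $1$ outside a ball of fixed radius. The operator $D_{t_1}$ on $L^2$-forms is the Kasparov product of Clifford multiplication by $d\rho$ with $d+d^*$. It therefore represents $\gamma_\G$.

\subsection{The homotopy}

The next proposition is a version of Lafforgue's homotopy between $\gamma$ and $1$ through Banach spaces of forms \cite[\S2.2]{Laf02}; see also \cite{Laf07}. We prove it in the form that we need.

\begin{prop}\label{Homotopy}
Let $p\in M_N(\A_\eps^+)$ be a self-adjoint idempotent with scalar part $p_0$. Then $\gamma_\G$ fixes the class $[p]-[p_0]\in K_0(C^*_r(\HH))$.
\end{prop}

We use the following index. Let $\BB$ be a unital Banach algebra graded by an inner involution, and let $\KK$ be a closed ideal. Let $\partial,\Theta\in\BB$ be odd elements with $\partial^2=0$ and $\partial\Theta+\Theta\partial=1$. Let $P$ be an even idempotent with $[\partial,P]\in\KK$.

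Modulo $\KK$, the elements $\partial'=P\partial P$ and $\Theta'=P\Theta P$ satisfy $\partial'^2=0$ and $\partial'\Theta'+\Theta'\partial'=P$. It follows that
$$(\partial'+\Theta'\partial'\Theta')^2=P\pmod\KK.$$
This odd element identifies the even and odd parts of $P$ modulo $\KK$, and so defines a class $\ind(P)\in K_0(\KK)$. The class is natural and homotopy invariant. It does not depend on $\Theta$, since the contractions form an affine space. It vanishes if $[\partial,P]=0$, since the identity above then holds in $\BB$.

\begin{proof}
We may assume that $\eps<t_1$. We construct an index along a path of parameters. It will vanish at one end and equal $(\gamma_\G-1)([p]-[p_0])$ at the other.

\medskip\noindent\emph{The complexes.}
For $2\leq q\leq\infty$, complete the compactly supported smooth $k$-forms on $X_z$ for the norm
$$\big\|x\mapsto\|\omega\|_{H^{m-k}(B(x,1))}\big\|_{L^q(X_z)}.$$
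These norms are invariant under isometries. Let $E_z^q$ be the sum of these spaces and of a copy of $\CC$ in degree $-1$. Define $\partial$ to be $d_t$ on forms, and put $\partial(1)=e^{-t\rho}$. An arrow $\eta$ acts trivially on $\CC$, and on forms by
$$U_\eta=e^{-\sigma\rho}\,\eta\,e^{\sigma\rho}=e^{\sigma\psi_\eta}\eta.$$
This is an action of $\HH$, and $\|U_\eta\|\leq Ce^{\eps\ell(\eta)}$ for $0\leq\sigma\leq\eps$.

The parameter $\theta=(q,t,\sigma)$ runs along the path $\Sigma$ made of three segments:
$$(\infty,\eps,\eps)\longrightarrow(\infty,\eps,0)\longrightarrow(\infty,t_1,0)\longrightarrow(2,t_1,0).$$
On this path, either $q=\infty$ and $t\geq\eps$, or $t>h$. So $e^{-t\rho}$ belongs to $E^q_z$, and $\partial$ is uniformly bounded.

\medskip\noindent\emph{The contraction.}
Choose a function $\varphi$ with $\varphi(0)=1$ such that $\xi\mapsto\varphi(\xi^2)$ is a Schwartz function with compactly supported Fourier transform. Put
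$$S=\varphi(\Delta),\qquad Q=d^*\,\frac{1-\varphi(\Delta)}{\Delta}.$$
Both operators have finite propagation. The operator $S$ is smoothing, commutes with $d$ and fixes constants. The operator $Q$ has order $-1$, and $dQ+Qd=1-S$.

Let $I$ be the Poincar\'e operator of the geodesic contraction onto $o_z$. It satisfies $dI+Id=1-\ev_{o_z}$. Since the contraction is $1$-Lipschitz, we have $|I\omega(x)|\leq\int_{[o_z,x]}|\omega|$. Define
$$\Theta=e^{-t\rho}\,(Q+SQ+SIS)\,e^{t\rho}$$
on forms of positive degree, and $\Theta=\ev_{o_z}Se^{t\rho}$ on functions. A direct computation gives $\partial\Theta+\Theta\partial=1$.

The terms with finite propagation are uniformly bounded on $E^q_z$. For the remaining term, let $x_j$ be the point of $[o_z,x]$ at distance $j$ from $x$. By convexity of the distance, the local norm of $e^{-t\rho}SISe^{t\rho}\omega$ at $x$ is at most
$$C\sum_{0\leq j\leq d(o_z,x)}e^{-tj}\,\|\omega\|_{L^2(B(x_j,C))}.$$
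For $q=\infty$ and $t\geq\eps$, this estimate is uniformly bounded and preserves vanishing at infinity. For $t>h$, it is dominated by the kernel $Ce^{-td(x,y)}$, which is bounded on every $L^q$ by Schur's test. Thus $\Theta$ is uniformly bounded along $\Sigma$.

\medskip\noindent\emph{The algebras.}
Consider families of operators $A_\theta(\eta)\colon E^q_{s(\eta)}\to E^q_{r(\eta)}$, multiplied by convolution over $\HH$, with the norm
$$\|A\|=\sup_{\theta\in\Sigma}\big\|\lambda\big(\eta\mapsto\|A_\theta(\eta)\|\big)\big\|.$$
The operators $\partial$ and $\Theta$ are such families, supported on the units. The formula $U(a)(\eta)=a(\eta)U_\eta$ defines a bounded homomorphism on $\A_\eps$.

Let $\KK_\varrho$ be the closure of the families given by smooth Schwartz kernels that are continuous in $\theta$, compactly supported in $\eta$, and supported within distance $\varrho$ of the base points. Let $\KK$ be the closure of $\bigcup_\varrho\KK_\varrho$. Let $\BB$ be the Banach algebra generated by $\KK$, $1$, the grading, $\partial$, $\Theta$ and $U(\A_\eps)$.

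The generators send compactly supported smooth forms to smooth forms of size $O(e^{-t\rho})$, and their transposes preserve compact supports. Such forms are approximated by their truncations, uniformly along $\Sigma$. Hence $\KK$ is an ideal of $\BB$.

On $\KK_\varrho$, the norms corresponding to the different values of $q$ are uniformly equivalent. So $\KK_\varrho$ is an algebra of continuous functions on $\Sigma$ with values in a fixed Banach algebra. By homotopy invariance and continuity of K-theory, evaluation at any $\theta\in\Sigma$ is an isomorphism on $K_0(\KK)$.

On forms, we have
$$\partial U_\eta-U_\eta\partial=(\sigma-t)\,d\psi_\eta\wedge U_\eta.$$
This operator maps $H^{m-k}$ to $H^{m-k-1}$, and its coefficient tends to zero at infinity with all its derivatives. By Rellich's lemma it is a norm limit of compactly supported smoothing operators, uniformly in $\theta$ and locally uniformly in $\eta$. On $\CC$ the commutator has rank one and can be truncated as above. Thus $[\partial,U(a)]\in\KK$ for $a\in C_c(\HH)$, and by continuity for $a\in\A_\eps$. The idempotent $P=U(p)$ therefore has an index in $K_0(\KK)$.

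\medskip\noindent\emph{The two ends.}
At the start of $\Sigma$ we have $\sigma=t$, and $\partial$ commutes with every $U_\eta$, also in degree $-1$. The index vanishes there. Hence it vanishes at every point of $\Sigma$.

At the end of $\Sigma$, the $E^2_z$ are Hilbert spaces on which $\HH$ acts unitarily. Evaluation maps $\BB$ to operators on the Hilbert $C^*_r(\HH)$-module $E^2\rtimes_r\HH$, and maps $\KK$ to compact operators. Let $\Lambda$ be $(1+D_{t_1}^2)^{(m-k)/2}$ on $k$-forms and $1$ on $\CC$. It identifies $E^2$ with $\CC\oplus L^2$, and turns $d_{t_1}$ into $d_{t_1}(1+D_{t_1}^2)^{-1/2}$.

For $0\leq\tau\leq1$, the operators $\Lambda^\tau\eta\Lambda^{-\tau}$ on $L^2$ are bounded uniformly in $\eta$. They differ from $\eta$ by compact operators, because changing the base point changes $D_{t_1}$ by an endomorphism that vanishes at infinity with all its derivatives. They give a homotopy of idempotents, constant modulo compact operators. We may thus compute the index with the unitary action on $\CC\oplus L^2$.

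On that space the complex is contractible, so $\partial+\partial^*$ is invertible. Take $\Theta=\partial^*(\partial+\partial^*)^{-2}$. Then $\partial+\Theta$ is homotopic to the phase of $\partial+\partial^*$. This phase is a compact perturbation of the normalized bounded transform of $D_{t_1}$, extended by zero on the odd summand $\CC$. It therefore represents $\gamma_\G-1$. Since it is invertible and commutes with $p_0$, the index is the Kasparov product $(\gamma_\G-1)([p]-[p_0])$. This product is thus zero.
\end{proof}

\subsection{The main theorem}\label{SectionMain}

For a Lie group $L$ with finitely many components, let $\gamma_L\in\kk^L(\CC,\CC)$ be its Kasparov element. We have $\gamma_L=1$ whenever $L$ is a-T-menable \cite{HK}. This includes amenable groups, $\GL_2(\R)$, $\GL_2(\CC)$, and the groups $\R^*_+\times O(k,1)$.

\begin{thm}\label{Main}
Let $(M,F)$ be a closed foliated manifold with nonpositively curved leaves, satisfying \textup{(A)} and \textup{(B)}, and let $G$ be its monodromy groupoid. Let $Y$ be a $G$-manifold whose vertical tangent bundle is of type $L$, with $\gamma_L=1$. Then the assembly map
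$$K_*^{\mathrm{top}}(G;C_0(Y))\longrightarrow K_*(C_0(Y)\rtimes_rG)$$
is an isomorphism. In particular, taking $Y=M$, the groupoid $G$ satisfies the Baum--Connes conjecture.
\end{thm}

\begin{proof}
First let $Y=Z$ have graded isometric vertical tangent bundle. By Corollary \ref{Representative} and Proposition \ref{Homotopy}, $\gamma_\G$ acts as the identity on $K_0(C^*_r(\HH))$. Replacing $Z$ by $Z\times\R$, with the trivial action on $\R$, gives the same conclusion for $K_1$. So the assembly map of $\G$ with coefficients in $C_0(\ZZ)$ is bijective. By Morita equivalence, the same holds for $G$ and $C_0(Z)$.

In general, let $\mathcal P\to Y$ be the equivariant principal $L$-bundle of the graded vertical tangent bundle. Let $L_c$ be a maximal compact subgroup of $L$, and put
$$Z=\mathcal P\times_LT^*(L/L_c).$$
Since $\gamma_L=1$, the Dirac element is a $\kk^L$-equivalence between $C_0(T^*(L/L_c))$ and $\CC$ \cite[\S5]{Kasparov}. We pull it back along the generalized morphism $G\ltimes Y\to L$ defined by $\mathcal P$ \cite{LeGall}. This shows that $C_0(Z)$ and $C_0(Y)$ are $\kk^G$-equivalent.

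It remains to check that the first case applies to $Z$. The tangent bundle along the fibres of $Z\to Y$ has an invariant metric, because $L$ acts properly on $T^*(L/L_c)$. The pullback to $Z$ of the graded vertical tangent bundle of $Y$ has an invariant reduction to $L_c$. So the vertical tangent bundle of $Z\to M$ is graded isometric.
\end{proof}

By Example \ref{ExB}, we obtain the following.

\begin{cor}
Let $F$ be a Riemannian foliation of a closed manifold with nonpositively curved leaves. If the leaves are locally symmetric, or have dimension at most three, then the monodromy groupoid of $F$ satisfies the Baum--Connes conjecture.
\end{cor}

\begin{rem}
Assumption (B) was used only in Step 2 of Theorem \ref{Haagerup}, and we have not removed it. We make no claim about the holonomy groupoid when it differs from the monodromy groupoid.
\end{rem}

\subsection{A link with transversally Rockland operators and discrete group actions}

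The fibres of $G\to M$ are Hadamard manifolds, so $G$ is a universal proper $G$-space. Hence $K_*^{\mathrm{top}}(G)$ is the compactly supported K-theory of the total space of $F^*$, and the assembly map is the longitudinal analytic index \cite{ConnesBook}. Theorem \ref{Main} therefore determines all the classes on which a transverse operator is to be evaluated.

\begin{cor}
Under the assumptions of Theorem \ref{Main}, the longitudinal index
$$K^*(F^*)\longrightarrow K_*(C^*_r(G))$$
is an isomorphism. In particular, $K_*(C_r^*(G))$ is finitely generated.

Suppose moreover that $G=\ho(F)$, and let $[P]\in K^0(C^*(\ho(F)))$ be the class of a transversally Rockland operator as in \cite{Cren}. There is a unique homomorphism
$$\ind_P\colon K_0(C^*_r(\ho(F)))\longrightarrow\Z$$
which sends the reduced index of every leafwise elliptic operator to the pairing of $[P]$ with its index in the full $C^*$-algebra.
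\end{cor}

\begin{proof}
The first assertion restates Theorem \ref{Main} for $Y=M$. For the second, compose the inverse of the reduced longitudinal index with the full one, and then with $[P]$.
\end{proof}

No amenability or K-amenability assumption is involved. We finally specialize to a foliation with a single leaf. If $\Gamma=\pi_1(M)$, then $G$ is equivalent to $\Gamma$, and the $G$-manifolds are the flat bundles $\widetilde M\times_\Gamma Y$.

\begin{cor}
Let $\Gamma$ be the fundamental group of a closed nonpositively curved manifold whose universal cover has finite asymptotic Assouad--Nagata dimension. For instance, $\Gamma$ may be a torsion-free cocompact lattice in a connected semisimple Lie group with finite centre. Let $\Gamma$ act smoothly on a manifold $Y$. The Baum--Connes conjecture for $\Gamma$ holds with coefficients in $C_0(Y)$ in each of the following cases.
\begin{enumerate}
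\item $Y$ is a surface, or $Y$ is a complex surface and the action is holomorphic.
\item The action preserves a conformal class of Riemannian or Lorentzian metrics.
\item The action preserves a contact structure in dimension three, an Engel structure, a $(2,3,5)$ distribution, or a strictly pseudoconvex CR structure.
\item $Y$ is the bundle of complete tangent flags, or the bundle of metrics, of an arbitrary smooth $\Gamma$-manifold.
\end{enumerate}
\end{cor}

\begin{proof}
We check that $TY$ is of type $L$ for an a-T-menable group $L$. In (1), take $L=\GL_2(\R)$ or $L=\GL_2(\CC)$. In (2), take the linear conformal group.

In (3), use the Lie filtration generated by the distribution. A graded automorphism of the osculating Lie algebra is determined by its restriction to the first layer. So $L$ is a closed subgroup of $\GL_2(\R)$ in the first three cases, and of $\R^*_+\times U(k)$ in the CR case.

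In (4), the tangent bundle of the flag bundle has an invariant filtration with one-dimensional quotients, so $L$ is diagonal. The tangent bundle of the bundle of metrics is graded isometric \cite{Connes86}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Connes86} A.~Connes, Cyclic cohomology and the transverse fundamental class of a foliation, in \emph{Geometric methods in operator algebras (Kyoto, 1983)}, Pitman Res. Notes Math. 123, 1986, 52--144.

\bibitem{ConnesBook} A.~Connes, \emph{Noncommutative geometry}, Academic Press, 1994.

\bibitem{Cren} C.~Cren, A transverse index theorem in the calculus of filtered manifolds, arXiv preprint, July 2022.

\bibitem{HK} N.~Higson and G.~Kasparov, E-theory and KK-theory for groups which act properly and isometrically on Hilbert space, \emph{Invent. Math.} 144 (2001), 23--74.

\bibitem{HLS} N.~Higson, V.~Lafforgue and G.~Skandalis, Counterexamples to the Baum--Connes conjecture, \emph{Geom. Funct. Anal.} 12 (2002), 330--354.

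\bibitem{JS} R.~Ji and L.~B.~Schweitzer, Spectral invariance of smooth crossed products, and rapid decay locally compact groups, \emph{K-Theory} 10 (1996), 283--305.

\bibitem{JL} M.~J{\o}rgensen and U.~Lang, Geodesic spaces of low Nagata dimension, \emph{Ann. Fenn. Math.} 47 (2022), 83--88.

\bibitem{Kasparov} G.~Kasparov, Equivariant KK-theory and the Novikov conjecture, \emph{Invent. Math.} 91 (1988), 147--201.

\bibitem{Laf02} V.~Lafforgue, K-th\'eorie bivariante pour les alg\`ebres de Banach et conjecture de Baum--Connes, \emph{Invent. Math.} 149 (2002), 1--95.

\bibitem{Laf07} V.~Lafforgue, K-th\'eorie bivariante pour les alg\`ebres de Banach, groupo\"ides et conjecture de Baum--Connes, with an appendix by H.~Oyono-Oyono, \emph{J. Inst. Math. Jussieu} 6 (2007), 415--451.

\bibitem{Laf10} V.~Lafforgue, Propri\'et\'e (T) renforc\'ee et conjecture de Baum--Connes, in \emph{Quanta of maths}, Clay Math. Proc. 11, 2010, 323--345.

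\bibitem{LS} U.~Lang and T.~Schlichenmaier, Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions, \emph{Int. Math. Res. Not.} (2005), 3625--3655.

\bibitem{LeGall} P.-Y.~Le Gall, Th\'eorie de Kasparov \'equivariante et groupo\"ides I, \emph{K-Theory} 16 (1999), 361--390.

\bibitem{MTY} Q.~Ma, S.~Tiwari and G.~Yu, Decay rate and the Baum--Connes conjecture for high rank cocompact lattices, arXiv:2612.24252.

\bibitem{Tu1} J.-L.~Tu, La conjecture de Novikov pour les feuilletages hyperboliques, \emph{K-Theory} 16 (1999), 129--184.

\bibitem{Tu2} J.-L.~Tu, La conjecture de Baum--Connes pour les feuilletages moyennables, \emph{K-Theory} 17 (1999), 215--264.

\bibitem{Weygandt} A.~Weygandt, Rapid decay for principal \'etale groupoids, arXiv:2304.12262.

\end{thebibliography}

\end{document}
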